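# Cubic Speedups in Parallel Sampling of Bipartite Perfect Matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a random perfect matching of any weighted bipartite graph on $n+n$ vertices can be approximately sampled in $\widetilde O(n^{1/3})$ parallel time with polynomially many processors. The permanent of any nonnegative matrix can be approximated within a factor $1\pm\epsilon$ with the same resources. We know of no published algorithm for either task that takes $o(n)$ parallel time. The best general reduction from sampling to counting takes $\widetilde O(\sqrt n)$ rounds, even when counting is free.

The main step is a fast way to rescale the rows and columns of a matrix so that a random, not necessarily perfect, matching is nearly perfect. In $\widetilde O(L)$ time we find a scaling with polynomially bounded entries under which a random matching is perfect with probability $\exp(-\widetilde O(n/L))$. The proof combines a form of entropic independence, an accelerated first-order method, and algebraic algorithms for minimum-weight matching.

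## 1 Introduction

Mulmuley, Vazirani, and Vazirani [MVV87] gave an RNC algorithm that finds a perfect matching, and asked whether a random one can also be generated in parallel. For bipartite graphs the sequential problem was solved by Jerrum, Sinclair, and Vigoda [JSV04], but their algorithm runs long Markov chains inside a long annealing schedule.

Progress on parallel sampling has mostly assumed that counting is easy. Anari, Burgess, Tian, and Vuong [ABTV23] obtained a nearly quadratic speedup of the sampling-to-counting reduction for entropically independent distributions and for planar perfect matchings. A quadratic speedup is now known for every distribution with a counting oracle [ABC+25]. For perfect matchings of general bipartite graphs, such an oracle has to compute permanents. Annealing, the usual way to estimate them, itself uses about $\sqrt n$ temperatures [ŠVV09]. We address the following question:

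> *Can bipartite perfect matchings be sampled in much less than $\sqrt n$ parallel time, with no counting oracle?*

We identify a nonnegative $n\times n$ matrix $A$ with a weighted bipartite graph on its rows and columns. The weight of a matching is the product of its edge weights, so $\operatorname{per}A$ is the total weight of the perfect matchings. The input has integer entries below $2^b$. We work in the PRAM model, and $\widetilde O(\cdot)$ hides powers of $\log(nb/\epsilon)$.

**Theorem 1** (Main, see also Theorem 19). *Let $\operatorname{per}A>0$ and $\epsilon\in(0,1)$. In $\widetilde O(n^{1/3})$ parallel time with $\operatorname{poly}(n,b,1/\epsilon)$ machines, one can*

1. *sample a perfect matching with probability proportional to its weight, up to total variation distance $\epsilon$;*
2. *estimate $\operatorname{per}A$ within a factor $1\pm\epsilon$, with probability at least $1-\epsilon$.*

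The $\widetilde O(n^{1/3})$ time is spent once, on computing $2n$ scaling factors. Each further sample takes $\widetilde O(1)$ time.

**Remark** (Scope). We do not place the problem in RNC, and Theorem 1 does not cover nonbipartite graphs. We have not tried to optimize the polynomial bounding the number of machines.

### 1.1 Matchings and scalings

For a graph with edge weights $w$, let $Z(w)$ be the total weight of *all* matchings, and let $\mu_w(M)=w(M)/Z(w)$. Unmatched vertices are called *holes*. Our basic subroutine samples from $\mu_w$.

**Theorem 2** (Bounded weights). *Let a graph on $n$ vertices have weights $0\le w_e\le\Lambda$, where $\Lambda\ge1$. In $\operatorname{polylog}(n\Lambda/\epsilon)$ time with $\operatorname{poly}(n\Lambda/\epsilon)$ machines, one can sample from $\mu_w$ up to total variation distance $\epsilon$, and estimate $Z(w)$ within a factor $1\pm\epsilon$ with probability $1-\epsilon$.*

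A *scaling* of $A$ is a matrix $W=(r_iA_{ij}c_j)$ with all $r_i,c_j>0$. Scaling preserves the distribution on perfect matchings, but it changes the *defect*
$$\Gamma(W)=\log\frac{Z(W)}{\operatorname{per}W}=-\log\Pr_{M\sim\mu_W}[M\text{ is perfect}].$$
By Theorem 2, it is enough to find a scaling with polynomially bounded entries and defect $O(1)$. The next result is what takes us below $\sqrt n$.

**Theorem 3** (Scalings of small defect). *Let $A$ have positive entries, and let $L\in[n]$. In $\widetilde O(L)$ time with $\operatorname{poly}(n,b)$ machines, one can find, with high probability, a scaling $W$ with row sums at most $2L^2$ and*
$$\Gamma(W)=O(n\log n/L).$$

Our tools also show that, for bipartite perfect matchings, very crude parallel counting suffices for parallel sampling.

**Corollary 4** (Sampling from counting). *Given the permanents of all $(n-1)\times(n-1)$ submatrices of $A$ up to polynomial factors, both tasks in Theorem 1 take $\widetilde O(1)$ time.*

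### 1.2 Techniques and algorithms

Suppose that $W$ has defect $\Gamma$, and multiply all its entries by $2^\ell$. A random matching then has $O(\Gamma/\ell)$ holes. We show that each doubling can be absorbed in $\widetilde O(1)$ time, and that each remaining pair of holes can be removed in $\widetilde O(1)$ time. Balancing the two costs, as in the algorithm of Hopcroft and Karp [HK73], gives time $\widetilde O(\sqrt\Gamma)$.

A doubly stochastic scaling can have defect $\Theta(n)$, so starting there gives $\widetilde O(\sqrt n)$. Starting from Theorem 3 gives $\widetilde O(L+\sqrt{n/L})$, and we take $L=\lceil n^{1/3}\rceil$.

**Algorithm 1** (Sampling a perfect matching).

1. Find a scaling $W$ of defect $\widetilde O(n^{2/3})$.
2. Add dummy rows and columns to absorb holes. Double $W$ a total of $\widetilde O(n^{1/3})$ times, rescaling the padded matrix each time.
3. Draw a sample, and keep only the dummies matched to original vertices.
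4. Delete those dummies one pair at a time, rescaling each time.
5. Sample matchings of the resulting scaling of $A$, and return a perfect one.

Step 1 is a convex program whose optimal scaling factors can be exponentially large, so small multiplicative updates to them are too slow. We instead optimize over the logarithms of the *edge weights*, which stay in a box of side $O(\log n)$. The long-range constraints go into a transportation problem, which the algebraic method of [MVV87] solves in RNC.

### 1.3 Further related work

Determinantal point processes now have RNC samplers [AHL+23, ACV24]. With a counting oracle, arbitrary distributions on $[q]^n$ can be sampled in $\widetilde O(\sqrt n)$ rounds [ABC+25], and some require $\widetilde\Omega(n^{1/3})$ rounds [AGR24]. The former bound gives $\widetilde O(n^{1/4})$ time for planar perfect matchings. For $\mu_w$ at a fixed uniform weight, Miao and Yin [MY26] obtain near-linear work and depth $\widetilde O(\min\{\Delta,m^{1/3},\sqrt n\})$ on graphs with $m$ edges and maximum degree $\Delta$. Teng [Ten95] showed an obstruction to simulating the standard matching chain in parallel.

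Sequentially, the permanent can be approximated in $\widetilde O(n^3)$ time [CGVY26], and an FPRAS for general graphs was recently announced [Ope26, LM26]. Deterministic algorithms reach approximation factors $(1+\epsilon)^n$ and $e^{o(n)}$ [DJ26, KLM26].

We use several earlier ideas:

- Recombining two matchings along their symmetric difference goes back at least to [RSW92] and also appears in [Ope26]. Entropy decay under recombination is studied in [CS18].
- Hole ratios and the switching inequalities between them come from [JSV04, BŠVV08].
- The influence bound in Section 6.2 adapts [BGK+07, CLV21].
- The method of Section 6.3 uses Sherman's area-convex regularizer [She17] and the optimistic view of acceleration in [WA18].

## 2 Overview

*Bounded weights.* Section 4 proves Theorem 2. We recombine approximate samples at two weights that differ by a constant factor. The KL error of the child is at most $4/5$ of the sum of the parents' errors. A recombination tree of logarithmic depth therefore suffices.

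*Tame scalings.* Section 5 studies scalings under which perfect matchings are easy to sample. We show how to restore this property after it degrades by a polynomial factor, and after a row and a column are deleted.

*Small defect.* Section 6 proves Theorem 3. An inequality for stable polynomials shows that row sums $L^2$ are compatible with defect $\widetilde O(n/L)$. With those row sums, $\mu_W$ satisfies a form of $O(L)$-entropic independence, which supplies the curvature needed for acceleration.

*Removing the holes.* Section 7 combines these results and proves Theorem 1. Two routine verifications are deferred to Section 8.

## 3 Preliminaries

Logarithms are natural. Functions of vectors and matrices, such as $e^\phi$ and $\phi^2$, are applied entrywise.

### 3.1 Divergences

We write $H$ for entropy and use the variational formula
$$\mathcal D_{\rm KL}(\nu\|\mu)=\sup_f\{\mathbb E_\nu f-\log\mathbb E_\mu e^f\}.\tag{1}$$
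For nonnegative vectors, let $\operatorname{Hel}(x,x')=\|\sqrt x-\sqrt{x'}\|_2^2$. If $x$ and $x'$ have the same sum, then $\sum_e x_e\log(x_e/x'_e)\ge\operatorname{Hel}(x,x')$.

### 3.2 Matchings

For a distribution $\nu$ on matchings, $m(\nu)$ is its vector of edge marginals. Let $p_v(G)$ be the probability that $v$ is a hole under $\mu_w$ on the graph $G$. Splitting on the partner of $v$ gives
$$\frac1{p_v(G)}=1+\sum_u w_{uv}\,p_u(G-v),\qquad m_{uv}=w_{uv}\,p_v(G)\,p_u(G-v).\tag{2}$$

**Lemma 5.** *The probability under $\mu_{sw}$ that all vertices of a given set are holes is nonincreasing in $s>0$.*

*Proof.* By (2) and induction on the number of vertices, $p_v$ is nonincreasing in $s$ and $sp_v$ is nondecreasing. The probability in question is a product of terms $p_v$ for induced subgraphs. ∎

### 3.3 Stable polynomials

A real polynomial is *stable* if it does not vanish when all variables have positive imaginary part. Heilmann and Lieb [HL72] proved that $\sum_M(-1)^{|M|}w(M)\prod_{v\text{ hole}}u_v$ is stable. In particular, the total weights of the matchings of each size form a log-concave sequence.

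For a nonnegative matrix $W$, substitute $u_j\mapsto-1/u_j$ on the columns and clear denominators. This shows that
$$P_W(u)=\sum_M W(M)\prod_{i\text{ unmatched row}}u_i\prod_{j\text{ matched column}}u_j$$
is stable. Stability implies pairwise negative correlation [BBL09], so a row and a column are positively correlated as holes. Thus
$$m_{ij}\ge W_{ij}\,p_i\,p_j.\tag{3}$$

Let $\operatorname{Cap}_\alpha(P)=\inf_{u>0}P(u)/\prod_vu_v^{\alpha_v}$.

**Lemma 6** ([AO17]; see also [GL21]). *Let $P,Q$ be multiaffine stable polynomials in the same variables, with nonnegative coefficients $P_S,Q_S$. For every vector $\alpha$ with entries in $[0,1]$,*
$$\sum_SP_SQ_S\ \ge\ \operatorname{Cap}_\alpha(P)\operatorname{Cap}_\alpha(Q)\prod_v\alpha_v^{\alpha_v}(1-\alpha_v)^{1-\alpha_v}.$$

### 3.4 Parallel primitives

We call a computation *fast* if it takes $\widetilde O(1)$ time on polynomially many machines, with any prescribed inverse-polynomial failure probability. We make polynomially many such calls, and condition on all of them succeeding.

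Let $\mathcal B$ be the set of doubly stochastic $n\times n$ matrices. For $x\in\mathcal B$, let $h(x)=\sum_e x_e\log(1/x_e)$, which lies in $[0,n\log n]$. For $L\in[n]$, define the convex set
$$\mathcal C=\Big\{\phi\in\mathbb R^{n\times n}:\ \phi_{ij}\ge-2\log n\ \text{ for all }i,j,\quad \sum_je^{\phi_{ij}}\le2L^2\ \text{ for all }i\Big\}.$$

**Proposition 7.** *Let the matrices $\xi$ and $\rho\ge0$ and the number $\lambda\ge1$ be polynomially bounded. The following tasks are fast.*

1. *Approximate $\arg\max_{x\in\mathcal B}\{\langle\xi,x\rangle+\lambda h(x)\}$ to inverse-polynomial accuracy.*
2. *Find numbers $y_v$ for the rows and columns with $y_i+y_j\le\xi_{ij}$ and $\sum_vy_v\ge\min_{x\in\mathcal B}\langle\xi,x\rangle-1$.*
3. *Minimize $\langle\xi,\phi\rangle+\langle\rho,\phi^2\rangle$ over $\phi\in\mathcal C$ to inverse-polynomial additive error.*

The proof is in Section 8.

## 4 Matchings with bounded weights

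Fix $q=5/4$. We use the following potential function, constructed in Section 8.

**Lemma 8.** *There are a rational constant $\delta\in(0,1/2)$ and a function $F(\theta,\alpha,\beta)$, defined for $|\theta-\frac12|\le\delta$ and $\alpha,\beta>0$, with these properties.*

1. *$F(\frac12,\alpha,\alpha)=\alpha^q$, and $F(\theta,\alpha,\beta)\ge(\alpha^\theta\beta^{1-\theta})^q$.*
2. *For fixed $\beta$, $F$ is concave as a function of $(\theta,\theta\alpha)$. For fixed $\alpha$, it is concave as a function of $(\theta,(1-\theta)\beta)$.*

Let $\mu=\mu_w$ and $\mu'=\mu_{w/(1+\delta)}$. Draw $X\sim\mu$ and $Y\sim\mu'$ independently, and let $U=X+Y$ be their multiset union. Given $U$, the matching $X$ contains every doubled edge, and independently takes one alternating half of each remaining path or cycle. On a path with an odd number of edges it takes the larger half with probability $\frac{1+\delta}{2+\delta}$. All other choices are fair.

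For arbitrary matchings $X,Y$, we call the result of applying this rule to $X+Y$ their *child*. Computing it by pointer jumping is fast.

**Lemma 9.** *For every positive function $f$ on matchings, and independent $X\sim\mu$ and $Y\sim\mu'$,*
$$\mathbb E\exp\big(q\,\mathbb E[\log f(X)\mid U]\big)\le(\mathbb Ef(X))^q.$$

*Proof.* We prove this more generally with both measures conditioned on all holes lying in a set $S$, by induction on $|S|$. Write $R=\exp\mathbb E[\log f(X)\mid U]$.

If $S=\emptyset$, the two measures coincide. By symmetry and Jensen's inequality, $R^2\le\mathbb E[f(X)f(Y)\mid U]$. So $\mathbb ER^2\le(\mathbb Ef(X))^2$, which suffices since $q\le2$.

Otherwise fix $v\in S$, and let $(M_1,M_2)$ be $(X,Y)$ in uniformly random order. Reveal whether $v$ is a hole of $M_1$, and then whether it is a hole of $M_2$. If the answers agree, stop. If they differ, follow the alternating path from $v$ to its end. Each step reveals the partner, if any, of one vertex in one matching.

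At any time, let $\theta$ be the conditional probability that $M_1$ is the one labelled $X$. Let $\alpha$ be the $\mu$-mean of $f$ over matchings consistent with the answers about $M_1$, and define $\beta$ likewise for $M_2$. Each transcript is a product event for $(M_1,M_2)$. Hence $\theta\alpha$ is the conditional mean of $f(X)\,\mathbf 1[M_1\text{ is labelled }X]$, and similarly for $(1-\theta)\beta$. So $\theta$, $\theta\alpha$ and $(1-\theta)\beta$ are martingales.

The final value of $\theta$ is $\frac12$, $\frac1{2+\delta}$ or $\frac{1+\delta}{2+\delta}$, so $|\theta-\frac12|\le\delta$ throughout. A query to $M_1$ leaves $\beta$ fixed, and a query to $M_2$ leaves $\alpha$ fixed. By Lemma 8, $F(\theta,\alpha,\beta)$ is a supermartingale starting at $(\mathbb Ef(X))^q$. It remains to show that, at the end,
$$\mathbb E[R^q\mid\text{transcript}]\le(\alpha^\theta\beta^{1-\theta})^q.$$

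If the first two answers agreed, then $\alpha=\beta$, and the revealed event is determined by $U$. We apply the induction hypothesis with $v$ deleted from the graph, or with $v$ removed from $S$.

Otherwise a path $\gamma$ has been revealed. Off $\gamma$, the matchings $X',Y'$ are independent samples from the two measures on the graph without the vertices of $\gamma$. They are also independent of the labelling. For $a=1,2$, put
$$R_a=\exp\mathbb E[\log f(X'\cup(M_a\cap\gamma))\mid X'+Y'].$$
Then $R=R_1^\theta R_2^{1-\theta}$. By induction, $\mathbb ER_1^q\le\alpha^q$ and $\mathbb ER_2^q\le\beta^q$. Hölder's inequality finishes the proof. ∎

**Corollary 10.** *If $X\sim\nu$ and $Y\sim\nu'$ are independent, the law $\chi$ of their child satisfies*
$$\mathcal D_{\rm KL}(\chi\|\mu)\le\tfrac45\big(\mathcal D_{\rm KL}(\nu\|\mu)+\mathcal D_{\rm KL}(\nu'\|\mu')\big).$$

*Proof.* Let $f>0$ have $\mathbb E_\mu f=1$, and define the function $R$ of $U$ as above. By (1) and Lemma 9,
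$$q\,\mathbb E_\chi\log f=\mathbb E_{\nu\otimes\nu'}\log R^q\le\mathcal D_{\rm KL}(\nu\otimes\nu'\|\mu\otimes\mu').$$
Take the supremum over $f$. ∎

*Proof of Theorem 2.* Let $w_i=(1+\delta)^{i-r}w$ for $0\le i\le r$, where $r=O(\log(n\Lambda))$ is chosen so that the weights $w_0$ sum to at most $\frac12$. To sample from $\mu_{w_0}$, include each edge independently with odds equal to its weight, and accept if the result is a matching. A trial succeeds with probability at least $\frac12$.

Let $X_{0,t}\sim\mu_{w_0}$ for all $t$. For $i\ge1$, let $X_{i,0}=\emptyset$, and let $X_{i,t}$ be the child of independent copies of $X_{i,t-1}$ and $X_{i-1,t-1}$. Let $D_{i,t}$ be the divergence of the law of $X_{i,t}$ from $\mu_{w_i}$. Then $D_{0,t}=0$ and $D_{i,0}\le\log Z(w)$. Corollary 10 and induction give
$$D_{i,t}\le8^i\,(9/10)^t\log Z(w).$$
By Pinsker's inequality, $X_{r,t}$ is accurate enough for some $t=O(\log(n\Lambda/\epsilon))$. It is computed by a binary tree of depth $t$, which has polynomial size. We run $O(t)$ parallel trials for each sample from $\mu_{w_0}$.

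For counting, note that
$$Z(e^{-1/n}w)/Z(w)=\mathbb E_{\mu_w}e^{-|M|/n}$$
is the mean of a variable in $[1/e,1]$. After $O(n\log(n\Lambda))$ such reductions, the weights sum to at most $\frac12$, and then $1/Z=\Pr[M=\emptyset]\ge\frac12$. We estimate all these means in parallel from polynomially many samples. ∎

## 5 Tame scalings

Let $B$ be a nonnegative $N\times N$ matrix with $\operatorname{per}B>0$, and let $B^{ij}$ be $B$ without row $i$ and column $j$. The *hole ratios* of $B$ are
$$g(i,j)=\operatorname{per}B^{ij}/\operatorname{per}B.$$
The probability that a random perfect matching uses the edge $ij$ is $B_{ij}g(i,j)$. Scaling by factors $r_i,c_j$ divides $g(i,j)$ by $r_ic_j$.

We call $B$ *$\Lambda$-tame* if its entries are at most $1$ and its hole ratios are at most $\Lambda$. We say *tame* when $\Lambda$ is bounded by a fixed polynomial.

**Lemma 11.** *For a tame matrix, it is fast to sample a perfect matching, to estimate the permanent, and to estimate all hole ratios to inverse-polynomial additive error.*

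*Proof.* Let $Z_k$ be the weight of the matchings with $k$ holes on each side. Then $Z_1/Z_0\le N^2\Lambda$, so $Z_k/Z_0\le(N^2\Lambda)^k$ by log-concavity. For $\sigma=2N^2\Lambda$, a sample from $\mu_{\sigma B}$ is therefore perfect with probability at least $\frac12$. Under this measure,
$$\operatorname{per}B=\sigma^{-N}Z(\sigma B)\Pr[\text{perfect}],\qquad g(i,j)=\sigma\,\frac{\Pr[\text{the holes are }i,j]}{\Pr[\text{perfect}]}.$$
Apply Theorem 2. ∎

**Lemma 12.** *For all rows $s,i$ and columns $j,j'$,*
$$g(s,j')\,B_{ij'}\,g(i,j)\le g(s,j).\tag{4}$$
*If $g(s,t)>0$, the hole ratio of $B^{st}$ at $(i,j)$ is at most $g(i,j)+g(s,j)g(i,t)/g(s,t)$.*

*Proof.* If $s=i$ or $j=j'$, then (4) follows from $B_{ij'}g(i,j')\le1$. Otherwise, the union of perfect matchings of $B^{sj'}$ and $B^{ij}$ consists of two paths, cycles and doubled edges. Adding the edge $ij'$ joins the two paths into one path from $s$ to $j$. The result splits into perfect matchings of $B^{sj}$ and $B$. Keeping the assignment on the cycles makes this a weight-preserving injection.

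For the second claim, superimpose a perfect matching and a matching with holes $s,i,t,j$. The path from $s$ ends at $t$ or $j$. Exchanging the two matchings on this path is injective and preserves weight. So the matchings with these four holes have weight at most $\big(g(s,t)g(i,j)+g(s,j)g(i,t)\big)\operatorname{per}B$. ∎

**Lemma 13.** *Let $a>0$ be a nonnegative combination of the vectors $g(s,\cdot)$, and suppose $a/\kappa\le\hat a\le\kappa a$. Multiply column $j$ by $\hat a_j$, and then scale each row to have maximum $1$. The result is $\kappa^2$-tame. In particular, it is fast to rescale a tame matrix to be $4$-tame.*

*Proof.* By (4), $a_{j'}B_{ij'}g(i,j)\le a_j$. The new hole ratio is $g(i,j)\max_{j'}B_{ij'}\hat a_{j'}/\hat a_j$, which is at most $\kappa^2$.

For the last claim, take $a_j=\sum_sg(s,j)$. Since $a_j\ge\sum_sB_{sj}g(s,j)=1$, Lemma 11 estimates it within a factor $2$. ∎

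*Proof of Corollary 4.* Apply Lemma 13 with $a_j=\sum_s\operatorname{per}A^{sj}$, and then Lemma 11. ∎

Deleting a row and a column is harder, because their hole ratio may be exponentially small. We reach that scale by repeated squaring.

**Lemma 14.** *If $B$ is tame and $g(s,t)\ge2^{-\operatorname{poly}}$, it is fast to find a $4$-tame scaling of $B^{st}$.*

*Proof.* First make $B$ $4$-tame. An *$\eta$-table* is a list of estimates with $|\hat g-g|\le(g+\eta)/4$ for all pairs. Lemma 11 gives one for $\eta=1/(8N^2)$. We show how to turn an $\eta$-table into an $\eta^2$-table, for any $\eta\le1/(8N^2)$.

Call a pair *known* if $\hat g\ge\eta$. On known pairs, $\hat g$ and $g$ agree within a factor $2$. On other pairs, $g\le2\eta$.

Fix a row $u$. Let $\tilde g(u,j)$ be the largest of the following numbers, or $0$ if there are none:

- $\hat g(u,j)$, if $(u,j)$ is known;
- $\hat g(u,j')B_{ij'}\hat g(i,j)$, where $(u,j')$ and $(i,j)$ are known.

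By (4), $\tilde g\le4g$. We claim that
$$g(u,j)\le8N^2\,\tilde g(u,j)+16N^4\eta^2.\tag{5}$$

We may assume that $(u,j)$ is not known. Call an edge *likely* if its marginal is at least $1/(2N^2)$. A likely edge has hole ratio at least $1/(2N^2)$, so it is a known pair. The perfect matchings that use only likely edges have weight at least $\frac12\operatorname{per}B$.

Superimpose such a matching $Y$ and a perfect matching $X$ of $B^{uj}$. Their union contains a path $u,j_1,i_1,j_2,\dots,j$ that starts with an edge of $Y$. The pair $(u,j_1)$ is known. Let $r$ be the first index for which $(u,j_{r+1})$ is not known. The edge $i_rj_{r+1}$ is likely, so (4) gives
$$g(u,j_r)B_{i_rj_r}\le4N^2\eta.$$
Delete $i_rj_r$ from $X$, and exchange the two matchings on the segment from $u$ to $j_r$. This produces perfect matchings of $B^{uj_r}$ and $B^{i_rj}$. Together with the deleted edge, they determine $(X,Y)$. Hence
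$$\tfrac12g(u,j)\le\sum g(u,j')B_{ij'}g(i,j),$$
where the sum is over $(i,j')$ with $(u,j')$ known and $g(u,j')B_{ij'}\le4N^2\eta$. A term is at most $4\tilde g(u,j)$ if $(i,j)$ is known, and at most $8N^2\eta^2$ otherwise. This proves (5).

Since $1\le\sum_ig(i,j)\le4N$, the number $\hat a_j=\tilde g(u,j)+\eta^2$ is within a polynomial factor of $g(u,j)+\eta^2\sum_ig(i,j)$. Lemma 13 therefore gives a tame scaling. Its factor $r_u$ on row $u$ is polynomially bounded, because $\sum_jB_{uj}g(u,j)=1$. Its hole ratios in row $u$ are $g(u,j)/(r_u\hat a_j)$. Estimating them by Lemma 11 determines $g(u,j)$ within $(g(u,j)+\eta^2)/4$. Doing this for all $u$ in parallel gives an $\eta^2$-table.

After logarithmically many rounds, $\eta\le g(s,t)$. The scaling built for $u=s$ is then tame, and its hole ratio at $(s,t)$ is at least inverse polynomial. By Lemma 12, it stays tame when row $s$ and column $t$ are deleted. Finish with Lemma 13. ∎

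**Remark 15** (Size of the numbers). Suppose that the nonzero entries and all hole ratios of a matrix lie in $[2^{-\operatorname{poly}},2^{\operatorname{poly}}]$. This holds for every matrix in Section 7 to which we apply Lemmas 13 and 14. In a tame scaling, the bound on hole ratios forces every $r_ic_j\ge2^{-\operatorname{poly}}$. The bound on entries, applied along one perfect matching, forces $\prod_ir_i\prod_jc_j\le2^{\operatorname{poly}}$. So every $r_ic_j\le2^{\operatorname{poly}}$ as well. Thus the hypothesis of Lemma 14 holds, and polynomially many bits suffice however often we rescale.

## 6 Scalings of small defect

In this section $A$ has positive entries, $n\ge2$, and $L\in[n]$.

### 6.1 Existence

**Lemma 16.** *Some scaling $W$ of $A$ has row sums at most $L^2$ and $\Gamma(W)=O(n\log n/L)$.*

*Proof.* Write $W_{ij}=A_{ij}e^{y_i+y_j}$, so that
$$\Gamma(W)=\log Z(W)-\sum_vy_v-\log\operatorname{per}A.$$
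Minimize this subject to row sums at most $L^2$. On a sublevel set, $\sum_vy_v$ is bounded below and the entries are bounded above. Since $A$ is positive, the entries are also bounded away from zero. So the minimum is attained.

The derivative of $\Gamma$ in $y_v$ is $-p_v$, where $p_v>0$ is the hole probability under $\mu_W$. The KKT conditions give multipliers $t_i\ge0$ such that the matrix $C_{ij}=t_iW_{ij}$ has row and column sums $p_v$. Every $t_i$ is positive, so every constraint is tight and $t_i=p_i/L^2$.

Let $k=\sum_ip_i=\sum_jp_j$, the sums being over rows and over columns respectively. By (3),
$$\frac{k^2}n\le\sum_jp_j^2=\frac1{L^2}\sum_{i,j}p_iW_{ij}p_j\le\frac1{L^2}\sum_{i,j}m_{ij}\le\frac n{L^2}.$$
Thus $k\le n/L$.

We apply Lemma 6 to $P=P_W$ and
$$Q(u)=\sum_MC(M)\prod_{i\text{ matched row}}u_i\prod_{j\text{ unmatched column}}u_j,$$
which is stable by the symmetry between rows and columns. Take $\alpha_i=p_i$ on rows and $\alpha_j=1-p_j$ on columns.

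The sum $\sum_SP_SQ_S$ runs over a matching of $W$ together with a matching of $C$ that covers exactly its holes. So it equals
$$\operatorname{per}(W+C)=\prod_i(1+t_i)\operatorname{per}W\le e^k\operatorname{per}W.$$
The vector $\alpha$ is the mean exponent of $P$ under $\mu_W$, so Jensen's inequality gives $\operatorname{Cap}_\alpha(P)\ge Z(W)$.

The matrix $C$ is a fractional matching of a bipartite graph, so it is the mean of a random matching. The corresponding random term of $Q$ has mean exponent $\alpha$. Bounding $Q(u)$ below by the geometric mean of that term gives $\log\operatorname{Cap}_\alpha(Q)\ge\sum_eC_e\log C_e$.

Altogether, with $H_2$ the binary entropy,
$$\Gamma(W)\le k+\sum_vH_2(p_v)+\sum_eC_e\log\frac1{C_e}\le k+2k\log\frac{en}k+k\log\frac{n^2}k.$$
This is $O(n\log n/L)$. ∎

### 6.2 Entropic independence

The next lemma is a Hellinger form of entropic independence [AJK+22].

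**Lemma 17.** *If $W$ is positive with row sums at most $2L^2$, then every distribution $\nu$ on matchings satisfies*
$$\operatorname{Hel}(m(\nu),m(\mu_W))\le60L\,\mathcal D_{\rm KL}(\nu\|\mu_W).$$

*Proof.* We first bound variances for any weights $w=e^\phi$ with row sums at most $4L^2$. Let $I_v(G)=\|\nabla_\phi\log p_v(G)\|_1$. Differentiating (2) gives
$$I_v(G)\le\sum_um_{uv}\big(1+I_u(G-v)\big).\tag{6}$$
Let $I$ be the largest value of $I_i$ over rows $i$ of induced subgraphs, and consider a row and subgraph attaining it. Put $p'_j=p_j(G-i)$ and $S=\sum_jw_{ij}p'_j$. Applying (6) twice gives $I\le2+\sigma I$, where
$$\sigma=\frac{\sum_jw_{ij}p'_j(1-p'_j)}{1+S}.$$
By Cauchy–Schwarz, $\sum_jw_{ij}(p'_j)^2\ge S^2/(4L^2)$. Since $S\le L(1+S^2/(4L^2))$,
$$1-\sigma\ge\frac{1+S^2/(4L^2)}{1+S}\ge\frac1{1+L}.$$
Hence $I\le2L+2$, and (6) bounds the value at a column by $I+1$. By (2),
$$\sum_f|\operatorname{Cov}(X_e,X_f)|=m_e\|\nabla_\phi\log m_e\|_1\le(2I+2)m_e\le10L\,m_e,$$
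where $X$ is the indicator vector of a random matching. It follows that, for every vector $\Delta$,
$$\operatorname{Var}\langle\Delta,X\rangle\le10L\,\langle m,\Delta^2\rangle.\tag{7}$$

Now let $\|\Delta\|_\infty\le1/(10L)$. Inequality (7) applies to the weights $We^{s\Delta}$ for $0\le s\le1$. Let $m_s$ be their marginals, and set $v(s)=\langle m_s,\Delta^2\rangle$. By Cauchy–Schwarz and (7),
$$v'(s)=\operatorname{Cov}_s\big(\langle\Delta^2,X\rangle,\langle\Delta,X\rangle\big)\le10L\|\Delta\|_\infty v(s)\le v(s).$$
So $v(s)\le3v(0)$. Write $m=m(\mu_W)$ and $m'=m(\nu)$. Integrating (7) twice gives
$$\log\mathbb E_{\mu_W}e^{\langle\Delta,X-m\rangle}\le15L\langle m,\Delta^2\rangle.$$

Choose $\Delta=\frac1{30L}\cdot\frac{\sqrt{m'}-\sqrt m}{\sqrt{m'}+\sqrt m}$. By (1),
$$\mathcal D_{\rm KL}(\nu\|\mu_W)\ge\langle\Delta,m'-m\rangle-15L\langle m,\Delta^2\rangle\ge\Big(\frac1{30L}-\frac1{60L}\Big)\operatorname{Hel}(m',m).\qquad∎$$

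### 6.3 Accelerated optimization

Let $z=(\nu,x)$ range over pairs consisting of a distribution on matchings and a matrix $x\in\mathcal B$. Define
$$V(z)=H(\nu)+\langle\log A,x\rangle,\qquad c(z)=m(\nu)-x,\qquad\rho(z)=m(\nu)+x.$$
Both $c(z)$ and $\rho(z)$ have $\ell_1$ norm at most $2n$. Over $\phi\in\mathcal C$, we minimize
$$\Psi(\phi)=\max_z\{V(z)+\langle\phi,c(z)\rangle\}=\log Z(e^\phi)+\max_{x\in\mathcal B}\langle\log A-\phi,x\rangle.$$

Put $K=\lceil3\log n\rceil$, so that $\|\phi\|_\infty\le K$ on $\mathcal C$. Set $\lambda=100K^2$ and $T=60\lambda L$. For iterates $\phi_t$ and $z_t=(\nu_t,x_t)$, write $V_t,c_t,\rho_t$ for the values at $z_t$, and let
$$\Phi_t=T\phi_0+\sum_{s=1}^t\phi_s,\qquad Q_t=\sum_{s=1}^tc_s,$$
$$J_t(z)=(T+t)V(z)+\langle\Phi_t,c(z)\rangle+\lambda h(x)-\langle\phi_t^2,\rho(z)\rangle.$$

**Algorithm 2** (One epoch). The input is $\phi_0\in\mathcal C$. For $t=1,\dots,T$:

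1. Let $z_t$ maximize $\hat J_t(z)=J_{t-1}(z)+V(z)+\langle\phi_{t-1},c(z)\rangle$.
2. Find $\phi_t\in\mathcal C$ minimizing $\langle Q_t,\phi\rangle+\langle\rho_t,\phi^2\rangle$ to additive error $1$.

Return $\bar\phi=\Phi_T/(2T)$, which lies in $\mathcal C$.

Each iteration is fast. The maximization in step 1 separates over $\nu$ and $x$. The maximizing distribution is $\nu_t=\mu_{W_t}$, where
$$\log W_t=\frac{\Phi_{t-1}+\phi_{t-1}-\phi_{t-1}^2}{T+t}.$$
This is entrywise at most an average of points of $\mathcal C$, so $W_t$ has row sums at most $2L^2$. We estimate $m(\nu_t)$ by Theorem 2 and $x_t$ by Proposition 7(1). Inverse-polynomial accuracy is enough to perform step 2 by Proposition 7(3). In the analysis, $z_t$ is the exact maximizer for the computed $\phi_0,\dots,\phi_{t-1}$. All numerical error is thus absorbed by the tolerance in step 2.

**Lemma 18.** *For every $\phi^*\in\mathcal C$,*
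$$\Psi(\bar\phi)\le\tfrac12\Psi(\phi_0)+\tfrac12\Psi(\phi^*)+O(n\log n/L).$$

*Proof.* Set $z_0=z_1$, and define
$$\zeta_t=(m(\nu_t),x_t),\quad\Delta_t=\phi_t-\phi_{t-1},\quad d_t=\|\sqrt{\zeta_t}-\sqrt{\zeta_{t-1}}\|_2,\quad v_t=\langle\rho_{t-1},\Delta_t^2\rangle^{1/2}.$$
We track the potential $Y_t=J_t(z_t)-\langle Q_t,\phi_t\rangle$. Note that
$$J_t(z)-\hat J_t(z)=\langle\Delta_t,c(z)\rangle-\langle\phi_t^2-\phi_{t-1}^2,\rho(z)\rangle.\tag{8}$$

*One step.* Let $t\ge2$. Since $z_{t-1}$ maximizes $\hat J_{t-1}$, Lemma 17 and the choice of $T$ give
$$\hat J_{t-1}(z_{t-1})-\hat J_{t-1}(z_t)\ge T\,\mathcal D_{\rm KL}(\nu_t\|\nu_{t-1})+\lambda\Big\langle x_t,\log\frac{x_t}{x_{t-1}}\Big\rangle\ge\lambda d_t^2.\tag{9}$$

The objective in step 2 at time $t-1$ exceeds its minimum by at least the squared $\rho_{t-1}$-weighted distance to the minimizer. The point $\phi_{t-1}$ is within $1$ of the minimum, and hence within distance $1$ of the minimizer. Therefore
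$$\langle Q_{t-1},\Delta_t\rangle+\langle\rho_{t-1},\phi_t^2-\phi_{t-1}^2\rangle\ge v_t^2/2-2.\tag{10}$$

From the definitions,
$$Y_t-Y_{t-1}=V_t+J_{t-1}(z_t)-J_{t-1}(z_{t-1})-\langle Q_{t-1},\Delta_t\rangle-\langle\rho_t,\phi_t^2-\phi_{t-1}^2\rangle.$$
Substitute (8), (9) and (10), and use $|\phi_s^2-\phi_{s-1}^2|\le2K|\Delta_s|$. We obtain
$$Y_t-Y_{t-1}\le V_t+2-\lambda d_t^2-\frac{v_t^2}2+3K\big\langle|\Delta_t|+|\Delta_{t-1}|,\ |\zeta_t-\zeta_{t-1}|\big\rangle.\tag{11}$$
Here $\Delta_t$ and $\Delta_{t-1}$ are repeated on both halves of $\zeta$.

Factor $\zeta_t-\zeta_{t-1}$ as $(\sqrt{\zeta_t}-\sqrt{\zeta_{t-1}})(\sqrt{\zeta_t}+\sqrt{\zeta_{t-1}})$. The second factor is within distance $d_t$ of $2\sqrt{\zeta_{t-1}}$, and within distance $d_t+2d_{t-1}$ of $2\sqrt{\zeta_{t-2}}$. Since $\|\Delta_s\|_\infty\le2K$, Cauchy–Schwarz bounds the last term of (11) by
$$3Kd_t\,(2v_t+2v_{t-1}+4Kd_t+4Kd_{t-1})\le\frac{v_t^2+v_{t-1}^2}4+90K^2d_t^2+6K^2d_{t-1}^2.$$

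*Summing.* Since $\lambda=100K^2$ and $d_1=0$, the negative terms of (11) absorb all these errors except $v_1^2/4\le2K^2n$. Directly from the definitions, $Y_1\le T\Psi(\phi_0)+V_1+\lambda n\log n$. Also $V_t\le\Psi(\phi^*)-\langle\phi^*,c_t\rangle$ for every $t$. Hence
$$J_T(z_T)+\langle Q_T,\phi^*-\phi_T\rangle\le T\big(\Psi(\phi_0)+\Psi(\phi^*)+2\big)+O(K^3n).$$

Step 2 gives $\langle Q_T,\phi^*-\phi_T\rangle\ge-2K^2n-1$. By (8), $J_T$ and $\hat J_T$ differ everywhere by $O(K^2n)$. So
$$J_T(z_T)\ge\max_zJ_T(z)-O(K^2n)\ge2T\,\Psi(\bar\phi)-O(K^2n).$$
Divide by $2T=\Theta(K^2L)$. ∎

### 6.4 Proof of Theorem 3

Let $W^*$ be the scaling from Lemma 16, and put $\phi^*=\max(\log W^*,-2\log n)$, which lies in $\mathcal C$. Raising the weights by a total of at most $1$ multiplies $Z$ by at most $e$. Thus
$$\Psi(\phi^*)\le\log\operatorname{per}A+\Gamma(W^*)+1.$$

Start with all entries of $\phi_0$ equal to $-\log n$. The function $\Psi$ is $2n$-Lipschitz in the sup norm, so $\Psi(\phi_0)-\Psi(\phi^*)\le4Kn$. Run $O(\log n)$ epochs, starting each from the previous output. By Lemma 18, in $\widetilde O(L)$ time we obtain $\phi\in\mathcal C$ with
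$$\Psi(\phi)\le\log\operatorname{per}A+O(n\log n/L).$$

Apply Proposition 7(2) to $\xi=\phi-\log A$, and set $W_{ij}=A_{ij}e^{y_i+y_j}$. Then $W\le e^\phi$, so its row sums are at most $2L^2$. Moreover,
$$\Gamma(W)\le\log Z(e^\phi)-\sum_vy_v-\log\operatorname{per}A\le\Psi(\phi)+1-\log\operatorname{per}A.\qquad∎$$

## 7 Removing the holes

**Theorem 19.** *Let $\operatorname{per}A>0$. In $\widetilde O(n^{1/3})$ time with $\operatorname{poly}(n,b)$ machines, one can compute a scaling of $A$ that has entries at most $1$ and is $8$-tame with probability at least $3/4$.*

*Proof.* We may assume that $n$ exceeds a large constant. Replace the zeros of $A$ by $1/(n!\,2^{bn})$. This at most doubles the permanent, so a $4$-tame scaling of the new matrix gives an $8$-tame scaling of the old one. Bit lengths remain polynomial.

Apply Theorem 3 with $L=\lceil n^{1/3}\rceil$. We get a scaling $W$ with $\Gamma(W)\le\Gamma_0$, for a known $\Gamma_0=O(n^{2/3}\log n)$. Put $\ell=\lceil\sqrt{2\Gamma_0+8}\,\rceil$, which is less than $n$.

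*Padding.* Add $d=2n^2$ dummy rows and $d$ dummy columns. With $\mathbf J$ denoting all-ones blocks, define
$$B_s=\begin{pmatrix}sW&\mathbf J/d\\ \mathbf J&\mathbf J\end{pmatrix},\qquad N=n+d.$$
A matching of $sW$ with $k$ unmatched rows extends to perfect matchings of $B_s$ with total extra weight $d!\prod_{a<k}(1-a/d)$. The product lies in $[\frac12,1]$.

The same count applies after one row and one column are deleted. If $d'$ dummy rows remain, the permanent lies between $\frac12d'!\,Z'$ and $d'!\,Z'$. Here $Z'$ is the total weight of the matchings of $sW$ that avoid the deleted original vertices.

Each hole ratio of $B_s$ is therefore within a factor $2$ of $d'!/d!$ times the probability, under $\mu_{sW}$, that those vertices are holes. So $B_1/(2L^2)$ is tame. By Lemma 5, doubling $s$ multiplies each hole ratio by at most $4$.

*Doubling.* Given a $4$-tame scaling of $B_s$, apply the same factors to $B_{2s}$ and halve all entries. The result is $32$-tame, and Lemma 13 makes it $4$-tame again. After $\ell$ fast steps, we have a $4$-tame scaling $B$ of $B_s$ with $s=2^\ell$.

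*Discarding unused dummies.* Sample a perfect matching of $B$ by Lemma 11. Let $D$ be its set of dummy–dummy edges, and let $k=d-|D|$. Then $k$ is the number of original rows matched to dummies. By the count above,
$$\Pr[k>\ell]\le2s^{-\ell}\,\frac{Z(W)}{\operatorname{per}W}\le2^{1-\ell^2}e^{\Gamma_0}<\frac1{100}.$$

Form $B_D$ by deleting the vertices of $D$ and setting the remaining dummy–dummy entries to zero. The probability of $D$ is $B(D)\operatorname{per}B_D/\operatorname{per}B$. Adding $D$ to a perfect matching of $B_D^{ij}$ gives a perfect matching of $B^{ij}$, from which $D$ can be recovered. So the expected sum of the hole ratios of $B_D$ is at most the corresponding sum for $B$, which is at most $4N^2$. By Markov's inequality, $B_D$ is $400N^2$-tame with probability at least $0.99$.

*Deleting the rest.* Suppose that both events hold. Since $k<n$ and $W$ is positive, all hole ratios of $B_D$ are positive. They stay positive as pairs of dummies are deleted, so Remark 15 applies. Use Lemma 14 to delete a dummy row and a dummy column, and repeat $k\le\ell$ times. What remains is a $4$-tame scaling of $W$, and hence of $A$.

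The total time is $\widetilde O(L+\ell)=\widetilde O(n^{1/3})$. ∎

*Proof of Theorem 1.* Run $O(\log(2/\epsilon))$ independent copies of Theorem 19 in parallel. For each output $B$, draw a matching from $\mu_{16n^2B}$ by Theorem 2, and return the first perfect one.

An exact draw, conditioned on being perfect, has the desired law for every scaling. By the proof of Lemma 11, each copy yields a perfect matching with probability at least $3/8$. Choosing the sampling errors to sum to at most $\epsilon/2$ proves the first claim.

For the second claim, estimate $\operatorname{per}B$ in each copy by Lemma 11, undo the scaling, and take the median. ∎

## 8 Deferred proofs

*Proof of Proposition 7.* Minimum-weight perfect matching with polynomially bounded integer weights is in RNC [MVV87]. By the standard reduction, so is minimum-cost flow with polynomially bounded integer capacities and costs.

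(1) Restrict $x$ to multiples of $1/P$, for a large polynomial $P$. By flow integrality, every point of $\mathcal B$ is entrywise within $1/P$ of a grid point of $\mathcal B$. So the optimum changes by an arbitrarily small inverse polynomial. The objective is separable and concave. Representing each entry by $P$ unit arcs, with rounded incremental costs, gives a minimum-cost flow problem. The objective is strongly concave, so a point of nearly optimal value is close to the maximizer.

(2) Round $\xi$ down to multiples of $1/n$ and find a minimum-weight perfect matching. Shortest-path distances in its residual graph give optimal dual variables.

(3) The problem separates over rows. Restrict each $e^{\phi_{ij}}$ to multiples of $1/(n^2P)$. Rounding down preserves feasibility and changes $\phi_{ij}$ by at most $1/P$. Each row is now a knapsack problem with a polynomial budget. It is solved by a balanced binary tree of $(\min,+)$ convolutions. ∎

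*Proof of Lemma 8.* Put $s=\theta-\frac12$ and $r=\log(\alpha/\beta)$. Define $F=(\alpha\beta)^{q/2}\psi(s,r)$, where
$$\psi(s,r)=1+4qs\sinh\frac r4+\Big(\frac12-Cs^2\Big)\Big(\cosh\frac r4-1\Big).$$
We choose the constant $C$ below, and then take a rational $0<\delta\le\min\{1/C,1/60\}$.

Clearly $F(\frac12,\alpha,\alpha)=\alpha^q$. For $|t|\le1$ and real $x$, we have $\cosh tx-1\le t^2(\cosh x-1)$ and
$$\sinh tx-t\sinh x\le|t|(\sinh|x|-|x|)\le|t|(\cosh x-1).$$
Adding these with $t=4qs$ and $x=r/4$ gives $e^{qsr}\le\psi$. This proves property 1.

The function $F$ is invariant under $(\theta,\alpha,\beta)\mapsto(1-\theta,\beta,\alpha)$, so it suffices to prove property 2 for fixed $\beta$. Move along a line in the coordinates $(\theta,\theta\alpha)$, and write $\sigma=\theta'$ and $\xi=(\log\alpha)'$. Then $(\log\alpha)''=-\xi^2-2\sigma\xi/\theta$. With $D=q/2+\partial_r$,
$$\frac{F''}{(\alpha\beta)^{q/2}}=\xi^2\,(D^2-D)\psi+2\sigma\xi\,\Big(D\psi_s-\frac{D\psi}\theta\Big)+\sigma^2\,\psi_{ss}.$$
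We bound the three coefficients.

- The function $\psi$ is a combination of $e^{-r/4}$, $1$ and $e^{r/4}$ with coefficients at least $1/5$. The operator $D$ multiplies these by $3/8$, $5/8$ and $7/8$. So $(D^2-D)\psi\le-\frac7{64}\psi\le-\frac1{25}\cosh\frac r4$.
- The middle coefficient is a combination of the same three functions. Since $C|s|\le1$, its coefficients are bounded independently of $C$. At $r=0$ it equals $q-q\theta/\theta=0$. So its absolute value is at most $c_1|\sinh\frac r4|$, for an absolute constant $c_1$.
- Finally, $\psi_{ss}=-2C(\cosh\frac r4-1)$.

Since $\sinh^2x\le2\cosh x\,(\cosh x-1)$, the quadratic form is negative semidefinite for $C=25c_1^2$. ∎
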